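# The $L^{n/2}$ norm of curvature controls volume growth and minimal volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian metric in dimension $n\ge3$ satisfies $\operatorname{Vol}B(p,r)\le C_n\big(1+\int_{B(p,2r)}|\mathrm{Rm}|^{n/2}\big)r^n$. We also prove that Gromov's minimal volume of a closed manifold is comparable to $\inf_g\int|\mathrm{Rm}|^{n/2}$. Neither result assumes an equation, a Ricci bound, a Sobolev inequality or non-collapsing. Consequences include a universal energy gap for collapse, Song's conjecture on the minimal volume of Einstein four-manifolds and complex surfaces, and diffeomorphism finiteness without a Ricci bound.

## 1. Results

Throughout, $n\ge3$, manifolds are connected, and
$$\mathcal E(g,U)=\int_U|\mathrm{Rm}_g|^{n/2}\,dV_g,\qquad \mathcal E(g)=\mathcal E(g,M).$$
The minimal volume of a closed manifold is $\operatorname{MinVol}(M)=\inf\{\operatorname{Vol}(g):|\sec_g|\le1\}$ [Gr].

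### Previous results

*Volume growth.* The compactness theorem of Tian and Viaclovsky [TV1, TV2] rests on the estimate $\operatorname{Vol}B(p,r)\le Vr^4$. They prove it for three classes of four-dimensional metrics of constant scalar curvature: half-conformally flat, harmonic curvature, and Kähler. Their constant $V$ depends on $\mathcal E(g)$, the Sobolev constant and $b_1(M)$. In [TV3] they show that one may either drop $b_1$ or replace the Sobolev bound by volume non-collapsing. Removing the Sobolev bound and treating collapse is Problem 3 of [TV2].

For general metrics, volume comparison is known under $L^p$ curvature bounds with $p>n/2$ [Ga, PW]; see [Ca2] for a survey. At $p=n/2$, the smoothing theory of Lee and Lee [LL] assumes both a Sobolev inequality and an upper volume bound. They ask whether the latter is needed.

*Topology.* Non-collapsed manifolds with bounded diameter and energy have finitely many diffeomorphism types if the Ricci curvature is bounded [AC], or bounded below [JW]. Lee and Lee ask whether the Ricci hypothesis can be removed.

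In dimension four, Streets [St] proved finiteness for small energy. He also obtained an F-structure when the energy is small relative to the oscillation of the volume radius, and raised the question of a universal threshold.

Cheeger and Tian [CT] developed the collapsing theory of Einstein four-manifolds. Song [So] bounded a weaker variant of MinVol linearly by the Euler characteristic, for Einstein four-manifolds and for complex surfaces of nonnegative Kodaira dimension. He conjectured the same bound for MinVol itself.

### New results

**Theorem A.** If $B(p,2r)$ has compact closure in a Riemannian $n$-manifold, then
$$\operatorname{Vol}B(p,r)\le C_n\big(1+\mathcal E(g,B(p,2r))\big)\,r^n .$$

**Theorem B.** For every closed $n$-manifold,
$$C_n^{-1}\operatorname{MinVol}(M)\le\inf_g\mathcal E(g)\le C_n\operatorname{MinVol}(M).$$

**Corollary 1.** There is $\varepsilon_n>0$ such that a closed $n$-manifold admitting a metric with $\mathcal E(g)<\varepsilon_n$ has an F-structure of positive rank. If $n\le4$, then moreover $\operatorname{MinVol}(M)=\inf\mathcal E=0$.

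**Corollary 2 (Song's conjecture).** If $M$ is a closed Einstein four-manifold, or a compact complex surface of nonnegative Kodaira dimension, then $C^{-1}\chi(M)\le\operatorname{MinVol}(M)\le C\chi(M)$ for a universal constant $C$.

**Theorem C.** Given $n,v,V,\Lambda$, only finitely many diffeomorphism types of closed $n$-manifolds admit a metric with
$$\mathcal E(g)\le\Lambda,\qquad \operatorname{Vol}(M)\le V,\qquad \operatorname{Vol}B(x,r)\ge vr^n\quad(x\in M,\ r\le1).$$

By Theorem A, a diameter bound may replace the bound on $\operatorname{Vol}(M)$.

Following [TV3], call $g$ *critical* if $\Delta\mathrm{Ric}=\mathrm{Rm}*\mathrm{Ric}$ for a fixed contraction $*$. This includes the three classes above. Let $r_{\mathrm{Rm}}(x)=\sup\{s:|\mathrm{Rm}|\le s^{-2}\text{ on }B(x,s)\}$.

**Theorem D.** A critical metric on a closed $n$-manifold satisfies
$$\operatorname{Vol}\{r_{\mathrm{Rm}}\le r\}\le C(n,*)\,\mathcal E(g)\,r^n\qquad\text{for all }r>0 .$$

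Theorems A and D apply to collapsing critical metrics, although we do not classify the collapsed limits. Theorem D cannot be replaced by pointwise $\varepsilon$-regularity. Indeed, the product of the unit $S^2$ with a hyperbolic surface is scalar-flat Kähler and conformally flat, and near a short geodesic it has large balls of small energy.

### Method

Section 3 treats metrics that are almost flat relative to the distance from finitely many "sources". A semilinear equation produces a conformal metric of bounded curvature, and a flux identity bounds its volume away from cylindrical necks. Sections 4 and 5 reduce an arbitrary metric to this situation. We run Ricci flow, stop it wherever $t|\mathrm{Rm}|$ reaches a small threshold, and pay for each stop with energy.

The equation is of Keller–Osserman and Loewner–Nirenberg type, and its gradient estimate resembles Colding's for Green functions [Co]. Rigidity of spherical cross-sections is also the mechanism in [TV1]. Building local Ricci flows by repeated conformal completion is due to Hochard [Ho] and Simon–Topping [ST].

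## 2. Standard facts

Constants $c,C>0$ depend only on $n$. We write $N_r(X)$ for the $r$-neighbourhood of $X$. The distance to the empty set is $+\infty$.

**(F1)** If $|\nabla^k\mathrm{Rm}|\le1$ for $k\le m$ on $B(x,1)$, then $\exp_x^*g$ is uniformly equivalent to the Euclidean metric, and bounded in $C^m$, on a ball of radius $c$. We take all local estimates and limits in these charts, so no injectivity radius bound is needed.

Suppose $m=20$ and $d$ is 1-Lipschitz. Averaging $d\circ\exp_x$ against a fixed radial bump function gives a smooth function $\tilde d$ with $|\tilde d-d|\le1$ and $|\nabla^k\tilde d|\le C$ for $1\le k\le12$.

**(F2)** If $r\le R$ and $|\mathrm{Rm}|\le C$ on $N_{3R}(X)$, then $\operatorname{Vol}N_R(X)\le C(r,R)\operatorname{Vol}N_r(X)$. This is Bishop–Gromov applied to a maximal $2r$-separated subset of $X$.

**(F3)** [Sh; Ha, §13] A complete metric with $|\mathrm{Rm}|\le k$ has a Ricci flow for time $c/k$, with $|\mathrm{Rm}|\le2k$ and $|\nabla^m\mathrm{Rm}|\le C_mkt^{-m/2}$. If any Ricci flow has $|\mathrm{Rm}|\le k\le1$ on a relatively compact unit ball during $[t-\frac12,t]$, then $|\nabla^m\mathrm{Rm}|\le C_mk$ at its centre at time $t$. Also $\Box|\mathrm{Rm}|\le c_n|\mathrm{Rm}|^2$, where $\Box=\partial_t-\Delta$.

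**(F4)** [Ha, §17] If $\mathrm{Ric}\le k$ along a minimizing geodesic $\gamma$, then $\int_\gamma\mathrm{Ric}(\dot\gamma,\dot\gamma)\le C\sqrt k$. Hence $\partial_td_t\ge-C\sqrt k$ under Ricci flow.

## 3. Metrics that are almost flat away from sources

A *source* is a pair $(y_i,r_i)\in M\times(0,\infty)$. Its *mass* is $m_i=r_i^{-n}\operatorname{Vol}B(y_i,r_i)$. A finite nonempty family of sources defines the 1-Lipschitz function
$$\rho(x)=\min_i\big(r_i+d(x,y_i)\big).$$

**Proposition 3.1.** There are $\delta,K,C>0$, depending only on $n$, such that the following holds. Let $(M,g)$ be closed, with
$$\rho^{2+k}|\nabla^k\mathrm{Rm}|\le\delta\qquad(0\le k\le10).\tag{3.1}$$

(a) For every positive $\delta$-Lipschitz function $D$,
$$\int_{\{\rho\le D\}}D^{-n}\,dV\le C\sum_{i:\ r_i\le KD(y_i)}m_i .$$

(b) $M$ has a metric $h'$ with $|\sec|\le1$ and volume at most $C\sum_im_i$. If $\operatorname{Vol}B(x,\rho(x)/2)\ge v\rho(x)^n$ for all $x$, then all unit $h'$-balls have volume at least $v/C$.

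A source with $\rho(y_i)<r_i$ never attains the minimum, so we discard it. Thus $\rho(y_i)=r_i$. Put $Y=\{y_i\}$. If source $i$ attains the minimum at $x$ and $\gamma$ is a minimizing geodesic from $y_i$ to $x$, then
$$\rho(\gamma(s))=r_i+s.\tag{3.2}$$

### Step 1. A conformal metric

Choose a smooth function $\Phi$ with $0\le\Phi\le2\rho^{-n-2}$ and $|\nabla\Phi|\le C\rho^{-n-3}$. We require $\Phi\ge\rho^{-n-2}$ within $\rho^{-2}g$-distance $n+1$ of $Y$, and $\Phi=0$ beyond distance $n+3$. Solve
$$\Delta w=2n\,w^{1+2/n}-\Phi .$$
Zero is a subsolution and a large constant is a supersolution. So a solution exists, and it is positive and smooth. The equation obeys the comparison principle. We claim that
$$c\rho^{-n}\le w\le C\rho^{-n}.$$

Fix $x$, and put $R=\rho(x)/2$ and $d_x=d(x,\cdot)$. By Laplacian comparison, $CR^n(R^2-d_x^2)^{-n}$ is a supersolution on $B(x,R)$ for large $C$. This gives the upper bound.

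For the lower bound, let $\mu=\min w\rho^n$ be attained at $x$, and write $\rho(x)=r_i+d(x,y_i)$.

If $d(x,y_i)<2nr_i$, then $\Phi\ge\rho^{-n-2}$ on $B(x,R)$ by (3.2). So $cR^{-n-2}(R^2-d_x^2)$ is a subsolution there for small $c$, which bounds $\mu$ below.

Otherwise put $b=r_i+d(y_i,\cdot)$. Along the geodesic (3.2) we have $\mathrm{Ric}\ge-(n-1)\delta s^{-2}$. The index form with linear test fields gives, at $x$ and in the barrier sense,
$$b\Delta b\le(1+\tfrac1{2n})(n-1)(1+\delta)<n .$$
Since $\mu b^{-n}$ touches $w$ from below at $x$, we get $2n\mu^{1+2/n}\ge n\mu(n+1-b\Delta b)\ge n\mu$. This proves the claim.

Now set
$$u=w^{-1/n},\qquad h=u^{-2}g,\qquad\phi=\log u,\qquad P=|\nabla u|_g^2=|\nabla\phi|_h^2 .$$
Then $c\rho\le u\le C\rho$. With $S=\Phi u^{n+2}/n$, the equation becomes $u\Delta_gu=(n+1)P-2+S$. Equivalently,
$$\Delta_h\phi=2(P-1)+S.\tag{3.3}$$

For the rest of this section, distances, norms and integrals refer to $h$ unless marked otherwise. Schauder estimates give $|\nabla\phi|+|\nabla^2\phi|+|\mathrm{Rm}_h|+S\le C$. Outside $N_C(Y)$ we have $S=0$ and $|\nabla^k\phi|\le C$ for $1\le k\le9$.

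### Step 2. Rigidity

Put $Q=|P-1|+|\nabla^2\phi|+d(\cdot,Y)^{-1}$.

**Lemma 3.2.** For each $\kappa>0$ there is $\eta(\kappa)>0$ with the following property. If $\delta\le\eta$, $d(x,Y)\ge1/\eta$ and $P(x)\ge1-\eta$, then $Q<\kappa$ on $B(x,10)$.

*Proof.* Let $\mathsf B=u\nabla_g^2u+du\otimes du-Pg$. Then $\nabla_h^2\phi=u^{-2}\mathsf B$, so $|\nabla^2\phi|=|\mathsf B|_g$. When $g$ is flat and $S=0$, we have $\operatorname{tr}_g\mathsf B=2(P-1)$, and Bochner's formula gives
$$\tfrac12u^2\Delta_gP-nu\langle\nabla u,\nabla P\rangle_g=|\mathsf B|_g^2+2P(P-1).\tag{3.4}$$

Call a sequence of data, with base points $x_k$, *admissible* if $\delta_k\to0$ and $d(x_k,Y_k)\to\infty$. Normalize $u_k(x_k)=1$. In the charts (F1), a subsequence of $u_k$ converges in $C^3$ to a positive solution with $S=0$ on a Euclidean ball of fixed radius.

Let $P^*$ be the supremum of $\limsup P(x_k)$ over all admissible sequences. It is finite, and it is attained by a diagonal argument. Moving the base points a bounded distance preserves admissibility, so $P\le P^*$ on every limit. On a limit attaining $P^*$ at the centre, (3.4) gives $P^*\le1$.

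Now suppose $\liminf P(x_k)\ge1$. Every limit then has $P\le1$, with equality at the centre. The strong maximum principle in (3.4) gives $P\equiv1$ and $\mathsf B\equiv0$. So $Q\to0$ uniformly on balls of a fixed radius about $x_k$. Repeating this a bounded number of times covers $B(x_k,10)$. The lemma follows by contradiction. ∎

### Step 3. Tubes

A *leaf* is a connected component of a level set of $\phi$. Fix a small dimensional constant $\kappa_0$, and call a leaf *good* if $Q<\kappa_0$ on it.

The second fundamental form of a leaf with respect to $g$ is $(\mathsf B+Pg)/(u\sqrt P)$. By the Gauss equation, where $Q\le\kappa\le\kappa_0$ the metric induced by $h$ has sectional curvature $1+O(\kappa+\delta)$. Leaves have dimension at least two. By Bonnet–Myers, good leaves therefore have diameter at most 4, and the leaf through $x$ is good whenever $Q<\kappa_0$ on $B(x,10)$.

Suppose $Q\le\kappa\le\kappa_0$ on a leaf $\Sigma$. Klingenberg's injectivity radius estimate and volume comparison on its universal cover give
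$$\int_\Sigma|\nabla\phi|=\big(1+O(\kappa+\delta)\big)\frac{\operatorname{Vol}S^{n-1}}{|\pi_1\Sigma|}.\tag{3.5}$$

Flow a good leaf along $\nabla\phi/P$, in both directions, for as long as it stays good. This sweeps out an open *tube* $T\cong\Sigma\times(s_0,s_1)$, with $\phi$ as second coordinate. Distinct tubes are disjoint. Put $a_T=\operatorname{Vol}S^{n-1}/|\pi_1\Sigma|$. Since $P\ge1-\kappa_0$ on $\overline T$, the flow extends to level $s_0$. By maximality, the leaf there contains a point $x_T$ with $Q(x_T)=\kappa_0$.

Let $\eta_0=\eta(\kappa_0)$. We will choose $\kappa_1\ll\kappa_0$, then a small $\eta_1\le\min(\eta(\kappa_1),\eta_0/2)$, then $K$, and finally $\delta$. **Constants $C_1$ may depend on $\kappa_1$ and $\eta_1$; constants $c,C$ do not.** Put
$$N=N_{1/\eta_1}(Y),\qquad G=\{P\ge1-\eta_1\}\setminus N .$$

By Lemma 3.2, the compact set $G$ is covered by tubes. So it meets finitely many of them, each in a compact set. From now on we consider only those tubes. Let $T'=\Sigma\times[s^-,s^+]$ be the part of $T$ between the first and last leaves $\Sigma^\pm$ that meet $G$. Lemma 3.2 gives $Q<\kappa_1$ on $\Sigma^\pm$, and $s^-\ge s_0+1$. Put
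$$M_0=M\setminus\bigcup T',\qquad M_1=M_0\setminus N .$$
On $M_1$ we have $S=0$ and $P<1-\eta_1$.

By Lemma 3.2 again, either $P(x_T)<1-\eta_0$ or $d(x_T,Y)<1/\eta_0$. Since $|\nabla P|\le C$, there is a ball $B_T\subset\Sigma\times(s_0,s_0+1)$ of radius $c$ such that
$$B_T\subset N\quad\text{or}\quad P<1-\eta_0/2\ \text{ on }B_T .$$
These balls are disjoint and lie in $M_0$. Bishop–Gromov gives $\operatorname{Vol}B_T\ge ca_T$.

### Step 4. Proof of (a)

Let $\mathcal M$ be the sum of masses in (a). Define
$$z=D/u,\qquad\psi=(1-1/z)_+,\qquad I(a)=\int_{\{z\ge a\}}z^{-1},\qquad H=\int_{M_1}\psi(1-P).$$
Fix a dimensional constant $z_0\le\frac14$ with $\{\rho\le D\}\subset\{z\ge z_0\}$. Since $D^{-n}dV_g=z^{-n}dV_h$, it suffices to bound $I(z_0)$. Almost everywhere,
$$|dz+z\,d\phi|\le\delta.\tag{3.6}$$

*Near the sources.* By (3.6), $\log(z+\delta)$ is $C$-Lipschitz. If $z(x)\ge z_0$ and $d(x,y_i)<1/\eta_1$, it follows that $r_i\le KD(y_i)$, provided $K$ is large and $\delta$ is small. Bishop–Gromov gives $\operatorname{Vol}B(y_i,1/\eta_1)\le C_1m_i$. Hence
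$$\operatorname{Vol}(N\cap\{z\ge z_0\})\le C_1\mathcal M.\tag{3.7}$$

*Moving toward a source.* Suppose $z_0\le z(x)\le3$, and follow the geodesic (3.2) backwards from $x$. Along it $D\ge D(x)-\delta\rho(x)\ge c\rho(x)$, so $z\ge c\rho(x)/\rho$. Within $h$-length $C$ we therefore reach either $Y$ or $\{z=6\}$. Also $N_c(\{z=6\})\subset\{3\le z\le12\}$. By (F2) and (3.7),
$$I(z_0)\le C\,I(3)+C_1\mathcal M.\tag{3.8}$$

*The flux identity.* The divergence theorem gives
$$\int_{M_0}\big(\psi\Delta\phi+\langle\nabla\psi,\nabla\phi\rangle\big)=\sum_T\beta_T,\qquad\beta_T=\int_{\Sigma^-}\psi|\nabla\phi|-\int_{\Sigma^+}\psi|\nabla\phi| .$$
On $\{z>1\}$, (3.6) gives $-\langle\nabla\psi,\nabla\phi\rangle\ge(P-C\delta)/z$. On $M_1\cap\{z\ge3\}$ we have $\psi\ge1/z$, so $\psi(1-P)+P/z\ge1/z$. Using (3.3), and (3.7) on $N$, we obtain
$$H+\int_{M_1\cap\{z\ge3\}}z^{-1}+\sum_T\beta_T\le C_1\mathcal M+C\delta I(z_0).\tag{3.9}$$

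*The tube terms.* By (3.6), $z$ and $\psi$ oscillate by at most $4\delta$ on each good leaf. Let $z(s),\psi(s)$ be their values along one flow line of $T$. Then $|z'+z|\le2\delta$. So $z$ decreases wherever $z\ge\frac14$, and $-\psi'\ge1/(2z)$ wherever $z>1$.

If $z(s^-)\le\frac12$, then $z<1$ on $T'$, and $T'$ contributes neither to $\beta_T$ nor to $I(3)$. Call the other tubes *relevant*. For them, (3.5) on $\Sigma^\pm$ gives
$$\begin{aligned}\beta_T&\ge a_T\big(\psi(s^-)-\psi(s^+)\big)-C(\kappa_1+\delta)a_T\\&\ge c\int_{T'\cap\{z\ge3\}}z^{-1}-C(\kappa_1+\delta)a_T .\end{aligned}\tag{3.10}$$
The error does not depend on the length of the tube.

For a relevant tube, $z\ge\frac14$ on $B_T$. So each point of $B_T$ lies in $N\cap\{z\ge z_0\}$, or in $\{z_0\le z\le3\}$, or in the part of $M_1$ where $\psi(1-P)\ge\eta_0/3$. Therefore
$$\sum_{T\text{ relevant}}a_T\le C\big(H+I(z_0)\big)+C_1\mathcal M.\tag{3.11}$$

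Combining (3.7)–(3.11),
$$H+I(z_0)\le C_1\mathcal M+C(\kappa_1+\delta)\big(H+I(z_0)\big).$$
All terms are finite. Choose $\kappa_1$ and $\delta$ so that $C(\kappa_1+\delta)\le\frac12$. Then $H+I(z_0)\le C_1\mathcal M$, which proves (a).

### Step 5. Proof of (b)

All constants are now dimensional. Take $D$ constant and so large that $z\ge3$ everywhere. Then $H\ge\frac23\eta_1\operatorname{Vol}M_1$ and every tube is relevant. Step 4 gives
$$\operatorname{Vol}M_0+\sum_Ta_T\le C\sum_im_i.\tag{3.12}$$
It remains to shorten each $T'$ with $s^+-s^->3$. On it, $h=P^{-1}ds^2+k_s$, where $k_s$ is the leaf metric.

The metrics $k_s$ have curvature close to 1 and bounded curvature derivatives through order six. By Klingenberg's estimate and Cheeger–Gromov compactness, their universal covers are $C^5$-close to the unit sphere when $\kappa_0$ and $\delta$ are small.

On these covers, the eigenfunctions with eigenvalue in $(n-2,n)$ therefore span a smooth rank $n$ bundle over $[s^-,s^+]$. The finite group $\Gamma=\pi_1\Sigma$ acts on it, preserving the $L^2$ product. Take an orthonormal frame $e=(e_1,\dots,e_n)$ that is parallel for a $\Gamma$-invariant metric connection. In this frame $\Gamma$ acts by a fixed orthogonal representation. The maps $e/|e|$ are equivariant and $C^3$-close to isometries. They descend to a smooth family of diffeomorphisms
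$$\Theta_s:\Sigma\to S^{n-1}/\Gamma,$$
and the pulled-back round metrics $\bar k_s$ are $C^2$-close to $k_s$.

Choose a smooth map $\alpha:[s^-,s^+]\to[s^-,s^+]$ equal to $s^\pm$ on the two end intervals of length one. Choose a diffeomorphism $\lambda:[s^-,s^+]\to[0,3]$ with $\lambda'=1$ on those intervals. Pull back the product metric of $(S^{n-1}/\Gamma)\times[0,3]$ by
$$(x,s)\mapsto(\Theta_{\alpha(s)}(x),\lambda(s)).$$
The result has bounded curvature and volume $3a_T$. On the two unit collars it equals $ds^2+\bar k_{s^\pm}$. There it is uniformly equivalent to $h$ and at bounded $C^2$ distance from $h$, so we interpolate with a cutoff.

Doing this in each long tube gives a metric on $M$ with bounded curvature. Its volume is at most $C\sum m_i$ by (3.12). A fixed rescaling gives $h'$.

Under the additional hypothesis in (b), $h$-balls of radius $c$ have volume at least $cv$. Every point lies within bounded $h'$-distance of such a ball on which $h'$ and $h$ are uniformly equivalent. Bishop–Gromov completes the proof. ∎

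## 4. Smoothing an arbitrary metric

Let $(M,g)$ be closed, let $U\subset M$ be open, and let $E>\mathcal E(g,U)$. Put $q=n/2>1$. Let $L$ be a large dimensional constant and put $\varepsilon=L^{-50}$. In Sections 4 and 5, the constants $c,C$ do not depend on $L$.

Put $\ell_j=2^{j-J}$ and $t_j=\ell_j^2$ for $0\le j\le J$. Take $J$ so large that the Ricci flow $g(t)$ starting from $g$ exists on $M\times[0,t_0]$, with $|\mathrm{Rm}|\le\varepsilon/t_0$ and $\mathcal E(g(t),U)\le E$. Set $g_0=g(t_0)$ and $\Omega_0=U$.

We construct metrics $g_j$ on $M$ and decreasing open sets $\Omega_j$ with the following properties. The flow extends to $\Omega_j\times[0,t_j]$. At time $t_j$ it equals $g_j$ and has $|\mathrm{Rm}|\le\varepsilon/t_j$. Throughout,
$$|\mathrm{Rm}|\le12\varepsilon/t,\qquad|\nabla^k\mathrm{Rm}|\le C\varepsilon t^{-1-k/2}\quad(k\le20).\tag{4.1}$$
For $j=0$ this follows from (F3).

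### The inductive step

Rescale so that $t_j=1$ and $t_{j+1}=4$. Let $d_j=\ell_j^{-1}d_{g_j}(\cdot,M\setminus\Omega_j)$. Let $\sigma=\sigma_j$ be its regularization (F1) on $\{d_j>1\}$, and put $\sigma=0$ elsewhere. If $\Omega_j=M$, put $\sigma=\infty$; the cutoffs below are then 1 and the barrier is 0.

Fix a smooth $\xi:\mathbb R\to[0,1]$ that vanishes exactly on $(-\infty,1]$ and equals 1 on $[2,\infty)$. The metric $\xi(\sigma/L)^{-2}g_j$ on $\{\sigma>L\}$ is complete and has $|\mathrm{Rm}|\le C/L$. By (F3) it has a Ricci flow for $1\le t\le4$ with $|\mathrm{Rm}|\le C/L$. This flow continues $g(t)$ on the compact set
$$W_j=\{\sigma\ge3L\}.$$

We next separate off the curvature created by the completion. The bound $|\nabla\mathrm{Rm}|\le C(t-1)^{-1/2}$ controls the change of the connection, so $|\nabla\sigma|+|\Delta_{g(t)}\sigma|\le C$ on $W_j$. For a large dimensional constant $A$, the function
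$$\theta_j=\exp\big(3L-\sigma+A(t-1)\big)$$
therefore satisfies $\Box\theta_j\ge2\theta_j$. In unscaled terms, $\theta_j$ scales like curvature.

Put $f_j=(|\mathrm{Rm}|-\theta_j)_+$ on $W_j$. It vanishes where $\sigma\le3L+1$, and we extend it by zero. Where $f_j>0$,
$$\Box f_j\le c_nf_j^2+2c_n|\mathrm{Rm}|\theta_j-2\theta_j\le c_nf_j^2-\theta_j.\tag{4.2}$$
Initially $f_j\le\varepsilon$, so the maximum principle gives $f_j\le2\varepsilon$.

On $\{\sigma\ge4L\}$ we have $\theta_j\le Ce^{-L}\le\varepsilon/100$, hence $|\mathrm{Rm}|\le3\varepsilon$. Apply the local estimate in (F3), using also the flow before time 1. This gives (4.1) on $\{\sigma\ge5L\}$ up to time 4. Only the bound on $|\mathrm{Rm}|$ is used, so the constants do not deteriorate with $j$.

Define
$$g_{j+1}=g_j+\xi(\sigma/L-4)\,\big(g(4)-g_j\big),$$
$$\Omega_{j+1}=\{\sigma>7L,\ |\mathrm{Rm}_{g(4)}|<\varepsilon/4\},\qquad Z_j=\{\sigma>7L\}\setminus\Omega_{j+1}.$$
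This completes the induction. The difference $g_{j+1}-g_j$ is supported in $W_j$ and has rescaled $C^{12}$ norm at most $C\varepsilon$.

Put $\hat g=g_J=g_{J+1}$ and $W_J=\Omega_{J+1}=\emptyset$. We record three consequences of the construction.

**(i)** Put $\Omega_{j+1}^+=\{\sigma_j>6L\}$ and $\Omega_0^+=M$. Then $\Omega_j^+$ contains the $g_j$-neighbourhood of $\Omega_j$ of radius $L\ell_j/4$. On $\Omega_j^+$ the flow satisfies (4.1), and $g(t_j)=g_j$.

**(ii)** On $\Omega_{j+1}$ we have $d_j\ge d_{j+1}+7L-1$. To see this, split a shortest path to $M\setminus\Omega_j$ where it first leaves $\Omega_{j+1}$. It follows that $W_{j+1}\subset\{\sigma_j>9L\}$, and that $\theta_{j+1}\ge\theta_j$ on $W_{j+1}$ at time $t_{j+1}$.

**(iii)** Let $j(x)$ be the largest $j$ with $x\in\Omega_j$, and put $j(x)=0$ for $x\notin U$. For $j=j(x)$, the ball $B_{g_j}(x,\ell_j)$ misses all $W_i$ with $i>j$. On this ball $\hat g=g_{j+1}$, which is $(1+C\varepsilon)$-equivalent to $g_j$. Moreover,
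$$|\nabla^k\mathrm{Rm}_{\hat g}|(x)\le C\varepsilon\ell_j^{-2-k}\qquad(k\le10).\tag{4.3}$$

### The energy estimate

Put $f=|\mathrm{Rm}|\mathbf 1_U$ for $t<t_0$, and $f=f_j$ for $t_j\le t<t_{j+1}$. By (ii), the barrier at a fixed point increases with time. Hence
$$|\mathrm{Rm}|\le f+\varepsilon/t_j\qquad\text{on }(\Omega_j^+\cap U)\times[0,t_j).\tag{4.4}$$

**Lemma 4.1.** We have $\int f^q\,dV_t\le2E$ for all $t<1$, and
$$\sum_{j<J}\int_{W_j\setminus W_{j+1}}f_j(t_{j+1})^q\,dV_{t_{j+1}}\le2E .$$

*Proof.* Let $F=f^q-A'tf^{q+1}$, where $A'$ is a large dimensional constant. Since $tf\le8\varepsilon$, for large $L$ we have
$$\tfrac12f^q\le F\le f^q,\qquad f^{q-1}\le\partial_fF\le qf^{q-1},\qquad\partial_f^2F\ge0 .$$
In the units of step $j$, (4.2) and $|\mathrm{scal}|\le C(f+\theta_j)$ give
$$\Box F-\mathrm{scal}\cdot F\le(qc_n+C-A')f^{q+1}-\theta_jf^{q-1}(1-Cf)\le0 .$$
This holds distributionally across $\{f=0\}$, because $F$ is a convex nondecreasing $C^1$ function of $|\mathrm{Rm}|-\theta_j$.

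Since $F$ has compact support in the interior of $W_j$, the scale-invariant integral $\int F\,dV_t$ is nonincreasing during each step. By (ii), at time $t_{j+1}$ it drops by at least the integral over $W_j\setminus W_{j+1}$. At time $t_0$ it is at most $E$. ∎

### The sources

We give $(M,\hat g)$ three families of sources.

1. *Curvature sources:* for each $j<J$, a maximal $2c_1\ell_j$-separated subset of $Z_j$, with radius $c_1\ell_j$. Here $c_1$ is a small dimensional constant.
2. *Boundary sources:* a finite $\ell_0$-net of $M\setminus U$, with radius $\ell_0$.
3. *Large sources:* a maximal $2L^3$-separated subset of $M$, with radius $L^3$.

**Lemma 4.2.** With these sources, $\hat g$ satisfies (3.1). We have $\rho\le10L\ell_j$ on $M\setminus\Omega_j$, and $\rho(x)\le3L^3\ell_{j(x)}$ everywhere. The curvature sources have total mass at most $C\varepsilon^{-q}E$. The large sources have total mass at most $\operatorname{Vol}_{\hat g}M$.

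*Proof.* We prove the first bound on $\rho$ by induction. The boundary sources give it for $j=0$. Let $x\in\Omega_j\setminus\Omega_{j+1}$. If $x\in Z_j$, then $\rho(x)\le3c_1\ell_j$. Otherwise $d_j(x)\le7L+1$. A $g_j$-shortest path from $x$ to $M\setminus\Omega_j$ then misses $W_{j+1}$ by (ii), and has $\hat g$-length at most $8L\ell_j$. So $\rho(x)\le18L\ell_j\le10L\ell_{j+1}$.

The large sources give $\rho\le3L^3$, and the second bound follows. With (4.3), this yields $\rho^{2+k}|\nabla^k\mathrm{Rm}_{\hat g}|\le CL^{36}\varepsilon\le\delta$.

The balls of the curvature sources at step $j$ are disjoint and lie in $\Omega_{j+1}^+\setminus W_{j+1}$, where $\hat g=g(t_{j+1})$. By the gradient bound in (4.1), $f_j(t_{j+1})\ge\varepsilon/(10t_j)$ on these balls if $c_1$ is small. Lemma 4.1 now bounds their total mass. The last assertion holds because the balls of the large sources are disjoint. ∎

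## 5. Comparing $g$ with $\hat g$

Define measures on $M$ by
$$\nu_j=\int_0^{t_j}(t/t_j)^{1/8}\,f^q\,dV_t\,\frac{dt}t .$$
By Lemma 4.1, $\nu_j(M)\le16E$.

**Lemma 5.1.** We have
$$dV_g\le C(dV_{\hat g}+\nu_J),\qquad dV_{\hat g}\le C(dV_g+\nu_J),\qquad d_g\le4d_{\hat g}+2 .$$

*Proof.* Fix $x$ and let $j=j(x)$. By (4.4), or by the choice of $t_0$ if $x\notin U$, we have $|\mathrm{scal}|\le C(t_j^{-1}+f^q)$ at $x$ for $t<t_j$. Apply Gronwall's inequality to $\partial_t\,dV_t=-\mathrm{scal}\,dV_t$ in both time directions. With (iii), this gives the volume inequalities.

For distances, we claim that $d_{g_j}(x,y)\le\ell_j$ implies $d_g(x,y)\le2\ell_j$. Rescale so that $t_j=1$, and measure distances within $\Omega_j^+$. There (4.1) gives
$$t^{C\varepsilon}g(1)\le g(t)\le t^{-C\varepsilon}g(1).\tag{5.1}$$

Suppose that at time $16^{-k}$ the points $x,y$ are joined by a chain of $2^k$ steps, each of length at most $\lambda_k$. We start with $\lambda_0=1$. By (F4), going back to time $16^{-k-1}$ increases the distance between consecutive points by at most $C\sqrt\varepsilon\,4^{-k}$. Inserting midpoints gives the next chain, with
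$$\lambda_{k+1}=\tfrac12\big(\lambda_k+C\sqrt\varepsilon\,4^{-k}\big).$$
Thus $\lambda_k\le2^{1-k}$.

By (5.1), the $g(t)$-balls of radius $2^{2-k}$ used at stage $k$ have $g(1)$-radius at most $8(3/4)^k$. So the whole construction stays in $B_{g(1)}(x,40)\Subset\Omega_j^+$, and the required minimizing geodesics exist. Letting $k\to\infty$ proves the claim.

Now traverse a $\hat g$-geodesic, taking from each point $x$ a step of length $\ell_{j(x)}/2$. By (iii) and the claim, this step has $g$-distance at most $2\ell_{j(x)}$. The last, possibly shorter, step has $g$-distance at most 2. ∎

The opposite distance comparison uses the energy.

**Lemma 5.2.** Assume $j\ge1$ or $U=M$. For $x\in\Omega_j$ put
$$B=B_{g_j}(x,\ell_j),\qquad a=\ell_j^{-n}\operatorname{Vol}_{g_j}B,\qquad\alpha=1+\nu_j(2B)/a,\qquad\gamma=\tfrac1{2n+2}.$$
Then $B_g(x,c\alpha^{-\gamma}\ell_j)\subset B$ and $\operatorname{Vol}_gB\le C\alpha^\gamma a\,\ell_j^n$.

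*Proof.* Rescale so that $t_j=1$. Unmarked balls refer to $g(1)$. Put $\beta=1/(32n)$ and $\tau=c_2\alpha^{-4}$, where $c_2$ is small. Call $y\in B$ *bad* if $|\mathrm{Rm}|(y,t)\ge4t^{\beta-1}$ for some $t\le\tau$.

By (4.1), $|\nabla\mathrm{Rm}|\le t^{-3/2}$ and $|\partial_t|\mathrm{Rm}||\le t^{-2}$. So for a bad pair $(y,t)$, (4.4) and (5.1) give $f\ge t^{\beta-1}$ on
$$B(y,ct^{1/2+2\beta})\times[t-ct^{1+\beta},t].$$
By Bishop–Gromov and (5.1), this ball has volume at least $ca\,t^{n/2+(2n+1)\beta}$ at those times. Therefore
$$\nu_j\big(B(y,\sqrt t)\big)\ge ca\,t^{1/8+(2+q+2n)\beta}\ge ca\,t^{1/4}.$$
In particular $\sqrt t\le C\tau^{1/4}\nu_j(B(y,\sqrt t))/a$. By Vitali's lemma, the bad set is covered by balls whose diameters sum to at most $C\tau^{1/4}\alpha\le\frac12$.

Any path from $x$ to $\partial B$ therefore has $g(1)$-length at least $\frac12$ in the part of $B$ that is not bad. At those points,
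$$\int_0^1|\mathrm{Rm}|\,dt\le4/\beta+C\varepsilon\log(1/\tau).$$
So the path has $g$-length at least $c\tau^{C\varepsilon}\ge c\alpha^{-\gamma}$. This proves the inclusion.

For the volume, apply Gronwall's inequality on $[0,\tau]$ with $|\mathrm{scal}|\le C(\tau^{-1}+\tau^{q-1}f^q)$. Then use (5.1):
$$\operatorname{Vol}_gB\le C\operatorname{Vol}_{g(\tau)}B+C\tau^{7/8}\nu_j(B)\le C\tau^{-C\varepsilon}a\le C\alpha^\gamma a.\qquad∎$$

## 6. Proofs of the main results

Fix $L>K$ large enough for Sections 4 and 5. Constants may now depend on $L$.

### Theorem A

Take a compact smooth domain containing $\overline{B(p,2r)}$ in its interior, double it, and extend the metric from a neighbourhood of the ball. We may thus assume that $M$ is closed. Rescale so that $r=R:=4L^2/\delta+6$, and apply Section 4 with $U=B_g(p,2R)$. Write $X=B_g(p,R)$. Unmarked balls, neighbourhoods and volumes refer to $\hat g$. By Lemma 5.1, it suffices to prove $\operatorname{Vol}X\le C(1+E)$.

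Apply Proposition 3.1(a) with
$$D=\min\Big\{L^2,\ \delta\,d_{\hat g}(\cdot,M\setminus U)+\frac{\ell_0}{2K}\Big\}.$$
Boundary sources and large sources have $r_i>KD(y_i)$, so they do not count. By Lemma 5.1, $D=L^2$ on $N_1(X)$. By Lemma 4.2, $\rho\le L^2$ on $N_1(M\setminus\Omega_J)$. Hence
$$\operatorname{Vol}N_1(X\setminus\Omega_J)\le CE.\tag{6.1}$$

On $N_{10}(\Omega_J)$ we have $|\mathrm{Rm}_{\hat g}|\le1$. Call $x$ *regular* if $x\in\Omega_J$ and $\nu_J(B(x,2))\le\operatorname{Vol}B(x,1)$. Take a maximal 4-separated set $\{x_i\}$ of nonregular points of $\Omega_J$. The 1-neighbourhood of all such points has volume at most
$$\sum_i\operatorname{Vol}B(x_i,5)\le C\sum_i\nu_J(B(x_i,2))\le CE.\tag{6.2}$$

Let $X_0$ consist of the points of $X\cap N_1(\Omega_J)$ that are nonregular or equal to $p$. By (6.1) and (6.2), $\operatorname{Vol}N_1(X_0)\le C(1+E)$. Put $X_{k+1}=\Omega_J\cap N_1(X_k)$. Then (F2) gives
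$$\operatorname{Vol}N_1(X_{k+1})\le\operatorname{Vol}N_2(X_k)\le C\operatorname{Vol}N_1(X_k).$$

At a regular point, Lemma 5.2 gives $B_g(x,c)\subset B(x,1)$. Start from a regular point of $X$ and follow a $g$-geodesic toward $p$ in steps of length $c/2$. Stop on reaching $p$ or a nonregular point. This shows that the starting point lies in $X_k$ for some $k\le2R/c+1$.

So the regular points of $X$ have volume at most $C(1+E)$. The remaining points are covered by (6.1) and (6.2). Finally let $E\downarrow\mathcal E(g,U)$. ∎

### Theorem B

A metric with $|\sec|\le1$ has $\mathcal E\le C\operatorname{Vol}$, which gives the second inequality.

For the first, let $E>\mathcal E(g)$ and rescale so that $\operatorname{Vol}_gM\le E$. Apply Section 4 with $U=M$. There are no boundary sources, and Lemmas 4.2 and 5.1 give
$$\sum_im_i\le C(E+\operatorname{Vol}_gM).\tag{6.3}$$
Proposition 3.1(b) yields $\operatorname{MinVol}(M)\le CE$. ∎

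### Theorem C

Apply Section 4 with $U=M$ and $E=\Lambda+1$, without rescaling. Fix $x$ and let $j=j(x)$. Lemma 5.2 and the non-collapsing hypothesis give $cv\alpha^{-n\gamma}\le C\alpha^\gamma a$. Hence
$$cv\le\alpha^{1/2}a\le(a^2+16Ea)^{1/2},$$
and so $a\ge c(n,v,\Lambda)$.

Now use (iii), Bishop–Gromov for $g_j$, and $\rho(x)\le3L^3\ell_j$. They give
$$\operatorname{Vol}_{\hat g}B_{\hat g}(x,\rho(x)/2)\ge c(n,v,\Lambda)\,\rho(x)^n .$$
By (6.3) and Proposition 3.1(b), $M$ has a metric with $|\sec|\le1$, bounded volume, and a uniform lower bound on the volume of unit balls. Its diameter is therefore bounded, and Cheeger's finiteness theorem applies. ∎

### Theorem D

We use the elliptic regularity of critical metrics [Ca1, §2.2]: if $|\mathrm{Rm}|\le k\le s^{-2}$ on $B(x,s)$, then $|\nabla^m\mathrm{Rm}|\le C_mks^{-m}$ on $B(x,s/2)$. No volume hypothesis is needed for this. In this proof constants may depend on $*$.

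Assume $g$ is not flat. For a small constant $\kappa$, put
$$b(y)=\kappa|\mathrm{Rm}|(y)^{-1/2},\qquad\rho_0(x)=\min_y\big(d(x,y)+b(y)\big).$$
Then $\rho_0$ is 1-Lipschitz, $\rho_0\le2r_{\mathrm{Rm}}$, and $|\mathrm{Rm}|\le\kappa^2\rho_0^{-2}$. Hence $\rho_0^{2+m}|\nabla^m\mathrm{Rm}|\le C\kappa^2\le\delta$ for $m\le10$.

Every minimizing $y$ lies in the compact set $Z=\{\rho_0=b\}$. For $y\in Z$ and a small $c\le1/11$, the gradient bound gives $|\mathrm{Rm}|\ge\frac12\kappa^2b(y)^{-2}$ on $B(y,cb(y))$. By Vitali's lemma, choose finitely many disjoint such balls $B(y_i,r_i)$ whose fivefold enlargements cover $Z$. As sources, they have total mass at most $C\mathcal E(g)$.

If $y\in Z\cap B(y_i,5r_i)$, then $b(y)\ge b(y_i)-5r_i\ge6r_i\ge r_i+d(y,y_i)$. Therefore $\rho\le\rho_0$, and (3.1) holds. Apply Proposition 3.1(a) with $D=2r$. ∎

### Corollary 1

Theorem B gives a metric with $|\sec|\le1$ and volume less than $C\varepsilon_n$. Its injectivity radius is small everywhere, so $M$ has an F-structure of positive rank [CG]. Sufficiently small minimal volume is zero in dimension three by [CG], and in dimension four by [Ro]. ∎

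### Corollary 2

The Gauss–Bonnet formula reads
$$\mathcal E(g)=32\pi^2\chi(M)+4\int|\mathrm{Ric}-\tfrac14\mathrm{scal}\,g|^2 .$$
With Theorem B, this gives the lower bound in all cases and the upper bound for Einstein manifolds.

A complex surface as in the statement is diffeomorphic to $X\#k\overline{\mathbb{CP}}{}^2$, with $X$ minimal and $\chi(X)\ge0$. If $X$ is of general type, then $\inf\int_X|\mathrm{Ric}|^2=8\pi^2c_1^2(X)$ by [Le2], and $c_1^2(X)\le3\chi(X)$ by the Miyaoka–Yau inequality. Otherwise $X$ either admits a Ricci-flat metric or is minimal elliptic. In the latter case it collapses with bounded Ricci curvature [Le1]. In every case $\inf\mathcal E\le C\chi(X)$ on $X$.

A metric can be made flat near $k$ points at arbitrarily small cost in energy. At each point, insert a scaled copy of a fixed metric on punctured $\overline{\mathbb{CP}}{}^2$ that is Euclidean outside a compact set. This gives $\inf\mathcal E\le C(\chi(X)+k)=C\chi(M)$ on $M$. Apply Theorem B. ∎
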